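\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{times}

\newcommand{\rz}{\mathbb{R}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Di}{\mathcal{D}'}
\newcommand{\WFA}{\mathrm{WF}_A}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\I}{\mathrm{i}}
\newcommand{\Vp}{\overline V_+}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{Hawking radiation of interacting quantum fields:
Analytic wavefront sets and a universal bound on the temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
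\maketitle

\begin{abstract}
\noindent
We prove that a black hole radiates with at least the Hawking
temperature into every non-classical local quantum field whose two-point
function satisfies the analytic microlocal spectrum condition. At all
late times the excitation probability of a generic detector outside the
hole has an exponential decay rate in the energy gap which is
asymptotically at most $2\pi/\kappa$, where $\kappa$ is the surface
gravity. No field equation, scaling limit or symmetry is assumed, so the
result covers interacting fields. The constant is sharp. We also show
that a state which is analytic across the future horizon cannot be a
ground state outside the hole, and can be a KMS state there only at the
Hawking temperature.
\end{abstract}

{\small \bf Mathematics Subject Classification (2020):}
81T20, 81T05, 83C57, 35A18, 35A20

\section{Introduction}

The best known prediction of quantum field theory on curved spacetimes is
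that a black hole of surface gravity $\kappa$ emits radiation of
temperature $\kappa/2\pi$ \cite{Haw}. Fredenhagen and Haag \cite{FH} gave
this prediction a form which does not refer to particles. A detector is
placed outside the hole and is coupled, at a late time, to a quantum
field. In a ground state it would stay unexcited. If instead the state is
regular at the horizon, the detector clicks, and the hole contributes to
the counting rate at energy gap $E$ a Planck factor
$(e^{2\pi E/\kappa}-1)^{-1}$ multiplied by a transmission coefficient.

For linear fields there are by now rigorous derivations in many
geometries, see \cite{FH,Ba,Hf,Dr}, and \cite{Al,UU} for recent
developments. They use the field equation to propagate the detector
backwards in time until it is concentrated near the horizon. This step
has no counterpart in an interacting theory. The radiation is then not
even expected to be thermal, because it is scattered on its way out
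\cite{LU,FH,Kay}. Fredenhagen and Haag concluded that for a realistic
theory ``no evaluation based on general principles seems possible''. That
the effect occurs at all for interacting fields has been generally
believed rather than proved, as Jacobson pointed out in
\cite[Sec.~4.6]{Ja}.

The rigorous results on interacting fields which we know of are of three
kinds. Those of the first kind concern equilibrium. They descend from the
theorem of Bisognano and Wichmann \cite{BW} and require a bifurcate
Killing horizon together with an invariant state \cite{Se,SV}; see
\cite{KW} for the linear case. Those of the second kind concern the
scaling limit at the horizon \cite{HNS,CMP}, and do not say what arrives
at a distant detector. The third kind is the theorem of Bouvier and
G\'erard \cite{BG}, who derived the radiation from a collapsing star in a
two-dimensional model of fermions with a localized interaction.

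In this article we show that the occurrence of the radiation, and a sharp
lower bound on its temperature, do follow from general principles. Let
$P(E)$ be the excitation probability of a detector with gap $E$ which is
switched on at a late time. Our main result, Theorem \ref{main}, says
that for a generic detector, switched slowly enough,
$$
 \limsup_{E\to\infty}\; e^{\beta E}P(E)=\infty
 \qquad\mbox{whenever}\qquad \beta>2\pi/\kappa\,.
$$
The field is only required to be local, not to be classical, and to have
a two-point function satisfying the analytic microlocal spectrum
condition. The spacetime may have any dimension $n\ge3$ and need not be
stationary. The horizon enters only through the exponential redshift of
the signals emitted close to it.

The method comes from the proof of the Reeh-Schlieder theorem by
Strohmaier, Verch and Wollenberg \cite{SVW}. They regard $\Phi(\cdot)\Omega$ as
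a Hilbert space valued distribution whose analytic wavefront set lies in
the forward light cone. They then use the fact that the support of a
distribution can have a boundary only where both conormal directions are
analytically singular. We apply this idea to the commutator, and we do so
twice. First, it shows that the commutator cannot vanish near the
boundary of the causal future of a point. Thus a region just outside the
horizon can always signal to the detector along the light cone, however
strong the interaction is. This replaces the field equation. Secondly, we
continue the field analytically around the horizon into the black hole,
where it commutes with the detector. If the detector were colder than
$\kappa/2\pi$, this would remove the conormal of the light cone from the
analytic wavefront set of the commutator, and signalling would be
impossible.

Other ingredients have a history as well. The continuation around the
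horizon was introduced for the modes of a free field by Unruh \cite{Un}
and by Damour and Ruffini \cite{DR}. The exponential redshift was
isolated as the essential geometric input in \cite{BLSV}. Lemma
\ref{tube} is a form of the timelike tube theorem of Borchers \cite{Bo},
which was extended to curved spacetimes by Strohmaier and Witten
\cite{SW}. Theorem \ref{cone} is similar in spirit to the result of
Borchers and Buchholz \cite{BB} that locality forces the boundary of the
energy-momentum spectrum to be Lorentz invariant. It plays the role of
the lower bound on the wavefront set which is assumed in \cite{PSV}.

The theorem concerns the exponential tail of the spectrum. We do not
compute the spectrum itself, which depends on the model, and we do not
prove that the state converges at late times. As in other axiomatic
results, the existence of the field is a hypothesis.

Sec.~2 contains the analytic tools, among them a comparison of two strips
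of analyticity on which the rest depends. In Sec.~3 we state our
assumptions on the field and prove that its commutator is supported on
the whole light cone. Horizons and detectors are described in Sec.~4, and
the main theorem is proved in Sec.~5. Sec.~6 treats stationary states and
shows that the bound is attained.

\section{Analytic continuation of Hilbert space valued distributions}

Let $\Hi$ be a Hilbert space with scalar product linear in the second
argument. The analytic wavefront set of an $\Hi$-valued distribution
$\Psi$ is defined as in the scalar case, with norms in place of absolute
values \cite[Def.~2.4]{SVW}. In particular
$\WFA(\langle\eta,\Psi\rangle)\subset\WFA(\Psi)$ for all $\eta\in\Hi$. We
recall that $\WFA(\overline u)=-\WFA(u)$. The following facts are
Theorems 8.5.6$'$, 8.4.15 and 9.6.3 of \cite{Ho}.

\begin{pro}\label{known}
Let $X\subset\rz^n$ be open and $u\in\Di(X)$.
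\begin{enumerate}
\item[1)] If the restriction of a real $C^2$ function $\rho$ to $\supp u$
 has a local minimum at $x$ and $d\rho(x)\neq0$, then
 $(x,\pm d\rho(x))\in\WFA(u)$.
\item[2)] Let $\WFA(u)\subset X\times\Gamma^\circ$, where $\Gamma^\circ$
 is the dual of an open convex cone $\Gamma$. Let $X_1$ be a ball with
 closure in $X$, and $\Gamma_1$ an open convex cone with closure in
 $\Gamma\cup\{0\}$. Then for some integer $m$ the restriction of $u$ to
 $X_1$ is the boundary value of a function $F$ which is holomorphic on
 $X_1+\I\{y\in\Gamma_1;\,|y|<1/m\}$ and satisfies
 $|F(x+\I y)|\le m|y|^{-m}$.
\item[3)] Let $u$ have compact support, let $\xi^0\neq0$ and $\ell>0$. If
 there is a $\delta>0$ such that
 $$
  \int u(x)\,e^{-\I\lambda\xi\cdot x-\lambda(x-x')^2/2\ell}\,dx
  =O(e^{-\delta\lambda}),\qquad\lambda\to\infty,
 $$
 uniformly for $(x',\xi)$ near $(x^0,\xi^0)$, then
 $(x^0,\xi^0)\notin\WFA(u)$.
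\end{enumerate}
\end{pro}

A consequence of 1) is the unique continuation principle
\cite[Prop.~5.3]{SVW}: a distribution on a connected real analytic
manifold with $\WFA(u)\cap-\WFA(u)=\emptyset$ is zero if it vanishes on
some non-void open set.

\begin{pro}\label{vector}
Statement 2) of Prop.~\ref{known} holds for $\Hi$-valued distributions,
with an $\Hi$-valued function $F$.
\end{pro}

\begin{proof}
Let $B_m$ be the set of $\eta\in\Hi$ for which $\langle\eta,\Psi\rangle$
has a representation as in 2) with the integer $m$. The representing
function $F_\eta$ is unique, and under the given bound the boundary value
is continuous with respect to locally uniform convergence (see
\cite[Thm.~3.1.15]{Ho} and its proof). Hence $B_m$ is closed by Montel's
theorem. It is convex and symmetric, and $\bigcup_mB_m=\Hi$. By Baire's
theorem some $B_m$ contains a ball about $0$. Thus
$F_\eta=\langle\eta,F\rangle$ for an $\Hi$-valued function $F$ which is
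weakly, and therefore strongly, holomorphic. It satisfies the bound after
increasing $m$.
\end{proof}

We call a function on a closed rectangle or strip {\sl holomorphic} if it
is continuous there and holomorphic in the interior. In the next
proposition one should think of $\phi_1$ and $\phi_2$ as fields along two
worldlines, applied to a state vector. A scalar product of two such
vectors is real if the fields commute.

\begin{pro}\label{strips}
Let $0<s_1<s_2$ and $c>0$. There is an $R>1$, depending only on these
numbers, with the following property. Let
$\phi_j:[-R,R]+\I[0,s_j]\to\Hi$, $j=1,2$, be holomorphic, and put
$w(x_1,x_2)=\langle\phi_2(x_2),\phi_1(x_1)\rangle$ on $Q=[-R,R]^2$.
Assume that
\begin{enumerate}
\item[1)] $\langle\phi_2(x_2),\phi_1(x_1+\I s_1)\rangle$ is real for all
 $(x_1,x_2)\in Q$,
\item[2)] $w$ is real on $Q\cap\{x_1-x_2\ge c\}$ or on
 $Q\cap\{x_2-x_1\ge c\}$.
\end{enumerate}
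Then $w$ is real on $[-1,1]^2$.
\end{pro}

\begin{proof}
We begin with the constants. Since $s_1<s_2$, there are $\eta\in(0,1)$
and $\ell>0$ with
\begin{equation}\label{gain}
 s_1-(1-\eta)s_2+\frac{s_1^2+s_2^2}{2\ell}<0.
\end{equation}
Choose $\epsilon\in(0,1]$ with $2\sqrt{\epsilon(c+3)}\le\eta$, put
$r=c+3+\sqrt{(c+3)/\epsilon}$, and take $R>r+1$ so large that
\begin{equation}\label{sides}
 2s_1+\frac{s_1^2+s_2^2-(R-r-1)^2}{2\ell}\le-1.
\end{equation}

Let $u=\Im w$ on $Q$, extended by zero, and suppose that $u$ does not
vanish on $[-1,1]^2$. By 2) there is a sign $\varsigma=\pm1$ such that
$\varsigma(x_1-x_2)\ge-c$ on $\supp u$. The function
$\rho=\varsigma(x_1-x_2)+\epsilon x_2^2$ attains its minimum on $\supp u$
at a point $x^0$, and $\rho(x^0)\le3$. It follows that
$\epsilon(x^0_2)^2\le c+3$ and $|x_1^0-x_2^0|\le c+3$, so that
$|x^0_j|\le r$. By Prop.~\ref{known},~1),
\begin{equation}\label{insing}
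 (x^0,\xi^0)\in\WFA(u),\qquad
 \xi^0=\varsigma\,d\rho(x^0)=(1,\,-1+2\varsigma\epsilon x_2^0),
\end{equation}
and $|\xi^0_2+1|\le\eta$.

We show that (\ref{insing}) is incompatible with 1). By (\ref{gain})
there are a $\delta\in(0,1)$ and a neighbourhood of $(x^0,\xi^0)$ whose
points $(x',\xi)$ satisfy $|x'_j|\le r+1$, $0<\xi_1\le2$, $\xi_2<0$ and
\begin{equation}\label{gain2}
 \xi_1s_1+\xi_2s_2+\frac{s_1^2+s_2^2}{2\ell}\le-\delta.
\end{equation}
The entire function
$k(x)=\exp(-\I\lambda\xi\cdot x-\lambda(x-x')^2/2\ell)$ satisfies
$$
 |k(x+\I y)|=\exp\lambda\Big(\xi\cdot y+\frac{|y|^2-|x-x'|^2}{2\ell}\Big).
$$
By (\ref{sides}) this is at most $e^{-\lambda}$ if $x\in\partial Q$ and
$0\le y_j\le s_j$. We may therefore shift the contours of integration
inside the rectangles at the cost of errors $O(e^{-\lambda})$. We first
shift $x_1$. Then we use 1) to exchange the two arguments of the scalar
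product, which makes the integrand holomorphic in $x_2$, and we shift
$x_2$. Up to such errors,
\begin{align*}
 \int_Qw\,k\,dx
 &=\int_Q\langle\phi_2(x_2),\phi_1(x_1+\I s_1)\rangle\,
   k(x_1+\I s_1,x_2)\,dx\\
 &=\int_Q\langle\phi_1(x_1+\I s_1),\phi_2(x_2)\rangle\,
   k(x_1+\I s_1,x_2)\,dx\\
 &=\int_Q\langle\phi_1(x_1+\I s_1),\phi_2(x_2+\I s_2)\rangle\,
   k(x_1+\I s_1,x_2+\I s_2)\,dx.
\end{align*}
This is $O(e^{-\delta\lambda})$ by (\ref{gain2}). In the corresponding
integral of $\overline w=\langle\phi_1(x_1),\phi_2(x_2)\rangle$ we shift
$x_2$ only. The result is again $O(e^{-\delta\lambda})$, because
$\xi_2s_2+s_2^2/2\ell\le-\delta$. All estimates are uniform in
$(x',\xi)$, and Prop.~\ref{known},~3) contradicts (\ref{insing}).
\end{proof}

The last lemma of this section will translate statements on analytic
continuation into statements on detectors.

\begin{lem}\label{window}
Let $\psi:[-L,L]\to\Hi$ be smooth, and for $E\ge0$ let
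$$
 A(E)=\int_{-L}^Le^{\I Et-Et^2/2L}\,\psi(t)\,dt.
$$
\begin{enumerate}
\item[1)] If $\psi$ extends holomorphically to $[-L,L]+\I[0,s]$, where
 $s\le L$, then $\|A(E)\|=O(e^{-(s-s^2/2L)E})$.
\item[2)] If $\|A(E)\|=O(e^{-sE})$, then $\psi$ extends holomorphically
 to every rectangle $[-R,R]+\I[0,s']$ with $R,s'<L$ and $s'+R^2/2L<s$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel is $e^{-Eq(t)}$ with $q(t)=-\I t+t^2/2L$, and
$\Re q(x+\I y)=y+(x^2-y^2)/2L$. On the upper side and on the vertical
sides of $[-L,L]+\I[0,s]$ we have $\Re q\ge s-s^2/2L$. This proves 1).

Under the assumption of 2) the function $S(z)=\int_0^\infty e^{Ez}A(E)\,dE$
is holomorphic for $\Re z<s$. Hence $S\circ q$ is holomorphic on the
convex set
$$
 D=\{x+\I y;\;|x|<L,\;|y|<L,\;y+x^2/2L<s\}.
$$
For $\Re z<0$ we have $S(z)=\int_{-L}^L\psi(t)(q(t)-z)^{-1}dt$. Now
$$
 G(\zeta)=\int_{-L}^L\frac{\psi(t)\,dt}{q(t)-q(\zeta)}
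 =\int_{-L}^L\frac{\psi(t)\,dt}{(t-\zeta)\,(-\I+(t+\zeta)/2L)}
$$
is holomorphic on $D\setminus\rz$. It agrees with $S\circ q$ near the
negative imaginary axis, and hence on the lower half of $D$. By Plemelj's
formula $G$ has continuous boundary values from both sides, and
$G(t+\I0)-G(t-\I0)=2\pi\I\,\psi(t)/q'(t)$. Therefore
$(2\pi\I)^{-1}q'\cdot(G-S\circ q)$ extends $\psi$ to the upper half of
$D$.
\end{proof}

\section{Quantum fields and their commutators}

From now on $M$ is a connected, globally hyperbolic, real analytic
spacetime of dimension $n\ge3$. We write $J(x)=J^+(x)\cup J^-(x)$ and use
the standard facts of causality theory \cite{ON}. In particular the
causal relation is closed. We denote by $\Vp$ the set of covectors which
are positive on all future directed timelike vectors.

\subsection{The assumptions}

Let $\Phi$ be a hermitian scalar quantum field on $M$, given in the GNS
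representation of a state on the Borchers-Uhlmann algebra, with cyclic
vector $\Omega\in\Hi$. It may be a basic field or a composite observable.
We only use the $\Hi$-valued distribution $\Psi(f)=\Phi(f)\Omega$ and the
commutator function
$$
 C(f,g)=\langle\Omega,[\Phi(f),\Phi(g)]\Omega\rangle .
$$
For real $f$ and $g$ one has $C(f,g)=2\I\,\Im\langle\Psi(f),\Psi(g)\rangle$.
Our assumptions are as follows.
\begin{enumerate}
\item[(A1)] {\sl Analytic microlocal spectrum condition:}
 $\WFA(\Psi)\subset\Vp$.
\item[(A2)] {\sl Locality:} $C(f,g)=0$ if the supports of $f$ and $g$ are
 causally separated.
\item[(A3)] {\sl The field is not classical:} $C\neq0$.
\end{enumerate}
By \cite[Prop.~2.6]{SVW}, (A1) follows from the condition introduced in
\cite[Def.~5.1]{SVW}, applied to the two-point function alone. All three
assumptions hold in the vacuum of every Wightman field on Minkowski
spacetime which is not a multiple of the identity, cf.\
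\cite[Thm.~5.2]{SVW}. For the Klein-Gordon field such states exist on
every analytic spacetime with an analytic Cauchy surface \cite{GW}.

\subsection{The commutator on the light cone}

For a free field the commutator is singular along the light cone because
singularities of solutions propagate. We show that a weaker statement,
which suffices for us, holds without any field equation.

\begin{lem}\label{tube}
Let $c_s:[0,1]\to M$, $0\le s\le1$, be a smooth family of timelike
curves. Let $Z$ be an open set which contains $c_0$ and the endpoints of
all $c_s$. Then $c_1$ has a neighbourhood on which every $u\in\Di(M)$
with $\WFA(u)\subset\Vp\cup-\Vp$ and $u|_Z=0$ vanishes.
\end{lem}

\begin{proof}
Extend the curves to a smooth family of local diffeomorphisms
$\Theta_s:[0,1]\times\overline B\to M$ with $\Theta_s(r,0)=c_s(r)$, where
$B\subset\rz^{n-1}$ is a ball about $0$. If $B$ is small, each family
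$\Theta_s(\cdot,b)$ satisfies the assumptions of the lemma. It is
therefore enough to show that $c_1$ misses $\supp u$.

Otherwise there is a first parameter $s_*>0$ for which $c_{s_*}$ meets
$\supp u$. For $s<s_*$ close to $s_*$, the compact set
$\Theta_s^{-1}(\supp u)$ contains points with $b\in B$, but no point with
$b=0$ or $r\in\{0,1\}$. So $|b|^2$ attains its minimum on this set at an
interior point with $b\neq0$. Its differential at that point annihilates
the timelike vector $\partial_r\Theta_s$ and is thus not causal. This
contradicts Prop.~\ref{known},~1).
\end{proof}

\begin{theorem}\label{cone}
Assume (A1)--(A3). If $y\in J^+(x)\setminus I^+(x)$, then
$(x,y)\in\supp C$.
\end{theorem}

\begin{proof}
For $x\in M$ let $\Z_x$ be the open set of all $y$ with
$(x,y)\notin\supp C$. Then $y\in\Z_x$ if and only if $x\in\Z_y$, and
$\Z_x\supset M\setminus J(x)$ by (A2). For real $f$ the distribution
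$C(f,\cdot)$ is the difference of $\langle\Psi(f),\Psi(\cdot)\rangle$ and
its complex conjugate. Its analytic wavefront set therefore lies in
$\Vp\cup-\Vp$. Applying Lemma \ref{tube} for all $f$ supported close to
$x$, we obtain the following rule.
\begin{enumerate}
\item[$(*)$] If the first curve and all endpoints of a smooth family of
 timelike curves lie in $\Z_x$, then so does the last curve.
\end{enumerate}
Suppose now that $y\in J^+(x)\setminus I^+(x)$ lies in $\Z_x$. We shall
deduce that $C=0$. If $y=x$ we go directly to Step 3. Otherwise let
$\gamma:[0,1]\to M$ be a null geodesic from $x$ to $y$.

{\sl Step 1: $\gamma(r)\in\Z_x$ for $0<r\le1$.} If not, there is a
largest $r_0\in(0,1)$ with $q=\gamma(r_0)\notin\Z_x$. We work in a convex
neighbourhood of $q$. Let $y'\in\Z_x$ be a slightly later point of
$\gamma$, and let $b(s)$, $|s|\le\epsilon$, be a short future directed
timelike curve in $\Z_x$ with $b(0)=y'$. The geodesic from $q$ to
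$b(\epsilon)$ is timelike. We prolong it into the past to a point $a$,
which we take so close to $q$ that $a\notin J^-(x)$. Since $a$ lies in
the chronological past of $y'$, there is an $\epsilon'>0$ such that the
geodesics from $a$ to $b(s)$, $-\epsilon'\le s\le\epsilon$, are all
timelike. The first of them misses $J^-(x)$ because $a$ does. It misses
$J^+(x)$ because it lies in $I^-(y)$ and $y\notin I^+(x)$. The last one
passes through $q$. So $q\in\Z_x$ by $(*)$, a contradiction.

The same argument applies with the time orientation reversed. Hence
$\gamma(r)\in\Z_{\gamma(r')}$ for any two distinct $r,r'\in(0,1)$.

{\sl Step 2: $p\in\Z_p$ for $p=\gamma(1/2)$.} We work in a causally
convex neighbourhood of $p$ which is contained in a convex one. Let
$p_\pm=\gamma(1/2\pm\epsilon)$ with $\epsilon$ small. Both points lie in
$\Z_p$ by Step 1. The squared geodesic distance has non-zero differential
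at $(p_-,p_+)$. This pair therefore has a neighbourhood in
$\Z_p\times\Z_p$ in which the timelike related pairs form a connected
open set $\mathcal N$.

Tilting $\gamma$ about $p$, we find a pair in $\mathcal N$ whose geodesic
passes through $p$. There is also a pair whose geodesic misses $J(p)$.
Indeed, since $n\ge3$, the future light cone of $p$ contains points $b_0$
which are arbitrarily close to $p_+$ and do not lie on $\gamma$. The
broken null geodesic from $p_-$ via $p$ to $b_0$ shows that
$b_0\in I^+(p_-)$. Move $p_-$ slightly into its future to a point $a$,
and $b_0$ slightly into its past to a point $b$. Then
$(a,b)\in\mathcal N$, $a\notin J^-(p)$ and $b\notin J^+(p)$, so the
geodesic from $a$ to $b$ misses $J(p)$. Joining the two pairs by a smooth
path in $\mathcal N$ and applying $(*)$ gives $p\in\Z_p$.

{\sl Step 3: if $p\in\Z_p$ for some $p$, then $C=0$.} Let $\Hi_1$ be the
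closure of the range of $\Psi$. For a non-void open set $O$ let $H(O)$ be
the closure of the real space of all $\Psi(f)$ with $f$ real and
supported in $O$. By (A1) and unique continuation, $H(O)+\I H(O)$ is
dense in $\Hi_1$.

Choose a neighbourhood $O_p$ of $p$ such that $C$ vanishes on
$O_p\times O_p$, and put $H=H(O_p)$. The scalar product is real on $H$,
and so $\Hi_1=H\oplus\I H$. This has two consequences. A vector of
$\Hi_1$ whose scalar products with $H$ are all real belongs to $H$.
Moreover, $H(O)\subset H$ implies $H(O)=H$.

Call a point good if it has a neighbourhood $O$ with $H(O)\subset H$. By
(A2) and these two observations, a point which is causally separated from
a good point is good. The equivalence classes generated by causal
separation are open, so there is only one, and every point is good. By a
partition of unity $\Psi(f)\in H$ for all real $f$. Thus $C=0$, contrary
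to (A3).
\end{proof}

\section{Horizons and detectors}

\subsection{Horizons}

By a {\sl laboratory} we mean a diffeomorphism $\iota$ from
$(t_0,\infty)\times Y$ onto an open subset of $M$ such that $\partial_t$
is future directed and timelike. Here $Y\subset\rz^{n-1}$ is an open
ball, which may be arbitrarily small.

\begin{definition}\label{hor}
Let $(\tau,z)$ be analytic coordinates centred at $p\in M$ with
$\partial_\tau$ future directed and timelike, and let $\tau_H(z)$ be a
smooth function with $\tau_H(0)=0$. For $\kappa>0$ put
$$
 \sigma=\tau-\tau_H(z),\qquad
 u=-\kappa^{-1}\log(-\sigma)\quad\mbox{for }\sigma<0.
$$
We call $\{\sigma=0\}$ a {\sl horizon of surface gravity $\kappa$} for
the laboratory if there are a neighbourhood $N$ of $p$ and a $c>0$ such
that for all sufficiently large $t$, all $y\in Y$ and all $x\in N$ the
following holds.
\begin{enumerate}
\item[(H1)] If $\sigma(x)\ge0$ or $u(x)>t+c$, then $x$ is causally
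 separated from $\iota(t,y)$.
\item[(H2)] If $\sigma(x)<0$ and $u(x)<t-c$, then $x\in J^-(\iota(t,y))$.
\end{enumerate}
\end{definition}

In other words, signals from behind the horizon never reach the
laboratory, and a signal emitted at distance $e^{-\kappa u}$ in front of
it arrives at time $u+O(1)$. Only one point of the horizon is involved.

\begin{pro}\label{examples}
In the following cases Def.~\ref{hor} is satisfied, for small $Y$, at
every point of the future event horizon of the laboratory.
\begin{enumerate}
\item[1)] Minkowski spacetime, with the accelerated laboratory
 $\iota(t,\varrho,y_\perp)=(\varrho\sinh\kappa t,\varrho\cosh\kappa t,y_\perp)$,
 $\varrho>0$.
\item[2)] The union of the exterior and black hole regions of a
 subextreme Kerr-Newman spacetime, with a laboratory at rest outside the
 ergoregion. Here $t$ is Boyer-Lindquist time and $\kappa$ is the usual
 surface gravity.
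\item[3)] The Vaidya spacetime $-(1-2m(v)/r)dv^2+2\,dv\,dr+r^2d\Omega^2$,
 where $m>0$ is analytic and increases to a limit $m_\infty$ with
 $\int_0^\infty(m_\infty-m)\,dv<\infty$. The laboratory is at rest at
 $r>2m_\infty$, $t=v$, and $\kappa=1/4m_\infty$.
\end{enumerate}
\end{pro}

\begin{proof}
No causal curve leads from the late laboratory to $N$, since causal
diamonds are compact. None leads from $\{\sigma\ge0\}$ to the laboratory.
It remains to show that the time of first arrival of signals from
$x\in N$ is $u(x)+O(1)$. For this purpose $-\sigma$ may be replaced by
any defining function of the horizon which is positive outside.

In 1) use the null coordinates $U,V=x^0\mp x^1$. A point $x$ near $p$
lies in the past of a late point $\iota(t,\varrho,y_\perp)$ if and only if
$$
 -U\ge\varrho\,e^{-\kappa t}
 +|x_\perp-y_\perp|^2/(\varrho\,e^{\kappa t}-V).
$$
The right hand side is comparable to $e^{-\kappa t}$.

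In 2) use the standard notation, with $dr_*=(r^2+a^2)\Delta^{-1}dr$. In
the exterior $g^{tr}=0$ and
$-g^{tt}/g^{rr}=\Delta^{-2}((r^2+a^2)^2-a^2\Delta\sin^2\theta)$. Hence
the covector $dt-dr_*+a^2(r^2+a^2)^{-1}dr$ is causal, and $t-r_*$ can
decrease only by a bounded amount along a future directed causal curve.
It is constant along the outgoing principal null geodesics. Once such a
geodesic has reached a fixed large sphere, any position in the laboratory
can be reached in bounded time. So the arrival time is $(t-r_*)(x)+O(1)$.
On $N$ the function $t+r_*$ is bounded and
$2r_*=\kappa^{-1}\log(r-r_+)+O(1)$, which proves the claim.

In 3) future directed causal curves satisfy $2\,dr\le(1-2m/r)\,dv$, with
equality for outgoing radial light rays. The horizon is formed by the
rays $r=r_H(v)$ with $2m\le r_H\le2m_\infty$. For a ray $r=r_H+\varrho$
outside the horizon,
$$
 \frac{d}{dv}\log\varrho=\frac{m}{r\,r_H}
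 =\kappa+O(m_\infty-m)+O(\varrho).
$$
Until the ray reaches the radius of the laboratory, $\varrho$ is bounded
and grows at least exponentially. Both error terms thus have bounded
integrals. The ray arrives at $v=-\kappa^{-1}\log\varrho(x)+O(1)$, and
changing the angular position takes a bounded time.
\end{proof}

\subsection{Detectors}

Fix a closed ball $Y_0\subset Y$. Let $\F$ be the Fr\'echet space of real
smooth functions on $\rz\times Y$ with support in $[-1,1]\times Y_0$. For
a {\sl profile} $f\in\F$ and large $t$, define $f_t\in C_0^\infty(M)$ by
$f_t(\iota(t',y))=f(t'-t,y)$.

Consider a two-level system with gap $E$ which is coupled to $\Phi(f_t)$
with a switching function $\chi(t)$. To lowest order in the coupling its
excitation probability is proportional to
$\|\int\chi(t)e^{\I Et}\Psi(f_t)\,dt\|^2$, cf.\ \cite{Un}. The switching
itself can excite the system, and to suppress this we take a Gaussian
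centred at time $T$:
\begin{equation}\label{prob}
 P_f(E;T,L)=\Big\|\int_{-L}^Le^{\I Et-Et^2/2L}\,\Psi(f_{T+t})\,dt\Big\|^2.
\end{equation}
The energy resolution of this detector is of order $\sqrt{E/L}$, which is
small compared with $E$ at high energies.

\begin{definition}\label{temp}
The {\sl late-time inverse temperature} measured with the profile $f$ is
$$
 \beta_f=\limsup_{L\to\infty}\;\limsup_{T\to\infty}\;\liminf_{E\to\infty}
 \Big(-\frac1E\log P_f(E;T,L)\Big)\in[0,\infty].
$$
\end{definition}

By Lemma \ref{window},~1), $\beta_f\ge2s$ whenever $t\mapsto\Psi(f_t)$
extends holomorphically to $0\le\Im t\le s$ for large $\Re t$. In a
stationary laboratory we therefore have $\beta_f\ge\beta$ in a KMS state
of inverse temperature $\beta$, and $\beta_f=\infty$ in a ground state.
In particular a finite value of $\beta_f$ is not an effect of the
switching.

\section{The analytic microlocal spectrum condition and Hawking radiation}

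In this section and the next we assume (A1)--(A3) and fix a laboratory
with a horizon of surface gravity $\kappa$. For a test function $g$
supported in $N\cap\{\sigma<0\}$ we write
$g\,d\mathrm{vol}=\hat g(u,z)\,du\,dz$, and we denote by $g_a$ the test
function which corresponds to $\hat g(u-a,z)$. The first step is to
continue $\Psi(g_a)$ in $a$ around the horizon.

\begin{lem}\label{around}
After shrinking $N$ the following holds. Let $g$ be real and let $g_a$ be
supported in $N$ for $a\ge-R$. Then $\varphi(a)=\Psi(g_a)$ extends
holomorphically to $[-R,R]+\I[0,\pi/\kappa]$. Moreover
$\varphi(a+\I\pi/\kappa)=\Psi(\check g_a)$ for a real test function
$\check g_a$ supported in $N\cap\{\sigma>0\}$.
\end{lem}

\begin{proof}
Near $p$ all vectors in a narrow cone about $\partial_\tau$ are future
directed and timelike. By (A1) and Prop.~\ref{vector}, $\Psi$ is near $p$
the boundary value of a function $F(\tau,z)$ defined for real $|z|<\delta$
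and complex $|\tau|<\delta$ with $\Im\tau>0$. This function is
continuous, holomorphic in $\tau$, and bounded by $m(\Im\tau)^{-m}$. We
take $N=\{|\sigma|<\sigma_0,\,|z|<\sigma_0\}$ with $\sigma_0$ so small
that $|\tau_H(z)|+\sigma_0<\delta$ on $N$. For $0<\Im\zeta<\pi/\kappa$
the number $-e^{-\kappa(u+\zeta)}$ lies in the upper half plane, so that
$$
 \varphi(\zeta)=\int\hat g(u,z)\,
 F\big(\tau_H(z)-e^{-\kappa(u+\zeta)},z\big)\,du\,dz
$$
is holomorphic.

Write $F=\partial_\tau^{m+1}F_0$, where $F_0$ is obtained by repeated
integration from $\tau=\I\delta/2$. Then $F_0$ is norm continuous up to
$\Im\tau=0$, and $\Psi=\partial_\tau^{m+1}F_0$ there. Under the integral
$\partial_\tau$ acts as $\kappa^{-1}e^{\kappa(u+\zeta)}\partial_u$.
Integrating by parts in $u$ we see that $\varphi$ is continuous on the
closed rectangle. Its boundary values are $\Psi$ smeared with
$\hat g(u,z)\,du\,dz$ at the points $\sigma=-e^{-\kappa(u+a)}$ for
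$\zeta=a$, and at the points $\sigma=+e^{-\kappa(u+a)}$ for
$\zeta=a+\I\pi/\kappa$.
\end{proof}

The second step is to choose $g$ so that it can signal to the detector.

\begin{pro}\label{setup}
There is a dense $G_\delta$ set $\G\subset\F$ with the following
property. For every $R>1$ there is a $T_0$ such that for all $f\in\G$ and
$T\ge T_0$ one can choose $g$ as in Lemma \ref{around} for which the
functions $\varphi(a)=\Psi(g_a)$ and $\psi(t)=\Psi(f_{T+t})$,
$a,t\in[-R,R]$, satisfy:
\begin{enumerate}
\item[1)] $\langle\psi(t),\varphi(a+\I\pi/\kappa)\rangle$ is real;
\item[2)] $\langle\psi(t),\varphi(a)\rangle$ is real if $a-t\ge2c+3$;
\item[3)] $\langle\psi(t),\varphi(a)\rangle$ is not real for some
 $(a,t)\in[-1,1]^2$.
\end{enumerate}
\end{pro}

\begin{proof}
For large integers $j$ let $N_j=N\cap\{\sigma<0,\,|u-j|<c+1\}$. Let
$\F_j$ be the closed subspace of those $f\in\F$ for which $C(f_j,g)=0$
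for all $g$ supported in $N_j$. Put $x'=\iota(j,y)$, where $y$ is the
centre of $Y_0$. By (H1) and (H2) the segment $z=0$, $|u-j|\le c+1/2$
starts in $J^-(x')$ and ends outside this set. It therefore contains a
point $x\in J^-(x')\setminus I^-(x')$. By Theorem \ref{cone},
$(x',x)\in\supp C$, and so $\F_j\neq\F$. By Baire's theorem
$\G=\F\setminus\bigcup_j\F_j$ is a dense $G_\delta$ set.

Given $f\in\G$ and $T$, let $j\le T<j+1$ and choose a real $g$ supported
in $N_j$ with $C(f_j,g)\neq0$. Then 3) holds with $a=0$ and $t=j-T$. If
$T$ is large, depending only on $R$, then $g_a$ is supported in $N$ for
$a\ge-R$, and (H1) applies on the support of $f_{T+t}$ for $|t|\le R$.
Now 1) follows from Lemma \ref{around}, (H1) and (A2). Finally,
$u>j-c-1+a$ on the support of $g_a$, whereas the laboratory time is less
than $j+t+2$ on the support of $f_{T+t}$. Hence 2) follows from (H1) and
(A2) as well.
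\end{proof}

We can now prove that the horizon radiates.

\begin{theorem}\label{main}
Let $\Phi$ be a quantum field satisfying (A1)--(A3) on a connected,
globally hyperbolic, real analytic spacetime of dimension $n\ge3$.
Suppose that a laboratory has a horizon of surface gravity $\kappa$. Then
$$
 \beta_f\le2\pi/\kappa
$$
for all profiles $f$ in the dense $G_\delta$ set $\G$. More precisely,
for every $\beta>2\pi/\kappa$ there is an $L_0$, and for every $L\ge L_0$
there is a $T_0$, such that
\begin{equation}\label{rad}
 \limsup_{E\to\infty}\;e^{\beta E}P_f(E;T,L)=\infty
 \qquad\mbox{for all }f\in\G,\;T\ge T_0.
\end{equation}
\end{theorem}

\begin{proof}
Put $s_1=\pi/\kappa$ and choose $s_2\in(s_1,\beta/2)$. Let $R$ be given
by Prop.~\ref{strips} for $s_1$, $s_2$ and the constant $2c+3$. Choose
$L_0>\max(R,s_2)$ with $s_2+R^2/2L_0<\beta/2$. For $L\ge L_0$ take $T_0$
as in Prop.~\ref{setup}, and so large that (\ref{prob}) is defined.

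Suppose that (\ref{rad}) fails for some $f\in\G$ and $T\ge T_0$. Then
$P_f(E;T,L)=O(e^{-\beta E})$. By Lemma \ref{window},~2), the function
$\psi(t)=\Psi(f_{T+t})$ extends holomorphically to $[-R,R]+\I[0,s_2]$. We
apply Prop.~\ref{strips} with $\phi_1=\varphi$ and $\phi_2=\psi$. Its
hypotheses are Lemma \ref{around} and statements 1) and 2) of
Prop.~\ref{setup}. Its conclusion contradicts statement 3). This proves
(\ref{rad}), and the bound on $\beta_f$ follows from Def.~\ref{temp}.
\end{proof}

\begin{rem}
The spacetime $M$ may be a causally convex part of a larger one. Nothing
is assumed about the metric or the state outside $M$. Within $M$,
condition (A1) was used at $p$ in Lemma \ref{around}, and elsewhere only
through Theorem \ref{cone}.
\end{rem}

\begin{rem}
The theorem is false with the smooth wavefront set in (A1). Let $\phi$ be
the Klein-Gordon field on the exterior of a Schwarzschild black hole, in
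its ground state, and let $\Phi=\chi(r)\phi$ with a smooth function $\chi$
which vanishes near the horizon and equals one in the laboratory.
Extended by zero, $\Phi$ satisfies (A2), (A3) and
$\mathrm{WF}(\Psi)\subset\Vp$, but $\beta_f=\infty$ for every $f$.
\end{rem}

\begin{rem}
Tensor fields are covered by contracting them with real analytic
sections. The theorem also holds for hermitian components of Fermi
fields, with the anticommutator in place of $C$. Step 3 in the proof of
Theorem \ref{cone} then reduces to unique continuation, since the
anticommutator function vanishes near $(p,p)$ only if $\Psi$ vanishes
near $p$. In the last proof one takes $\phi_2=\I\psi$.
\end{rem}

\section{Stationary states and the Hawking temperature}

Theorem \ref{main} holds at every late time, but it makes no claim of
uniformity in $T$. For stationary states this issue disappears, and the
result can be expressed without switching functions.

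Let $\E\subset M$ be an open set containing the laboratory. Let $h_t$ be
a one-parameter group of isometries of $\E$ with
$h_s\iota(t,y)=\iota(t+s,y)$. We call the state {\sl stationary in $\E$}
if the restriction of its two-point function to $\E$ is invariant under
$h_t$. There is then a self-adjoint operator $K$ on the closed span of
the vectors $\Psi(f)$, $\supp f\subset\E$, such that
$e^{\I tK}\Psi(f)=\Psi(f\circ h_{-t})$. Let $\nu_f$ be the spectral
measure of $-K$ in the vector $\Psi(f_T)$. It does not depend on $T$. Up
to a constant factor it is the transition rate, as a function of the gap
$E$, of a detector which is never switched off.

\begin{cor}\label{stat}
If the state is stationary in $\E$, then for all $f\in\G$ and
$\beta>2\pi/\kappa$,
$$
 \int e^{\beta E}\,d\nu_f(E)=\infty.
$$
In particular the state is not a ground state in $\E$, and the detector
is excited at a non-zero, constant rate at arbitrarily high energies.
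\end{cor}

\begin{proof}
If the integral is finite, $\Psi(f_T)$ lies in the domain of
$e^{-\beta K/2}$. Then $t\mapsto\Psi(f_{T+t})$ extends holomorphically to
$0\le\Im t\le\beta/2$. Hence $\beta_f\ge\beta$, contrary to Theorem
\ref{main}.
\end{proof}

This applies to any stationary late-time limit of a collapse for which
(A1)--(A3) hold, and thus to any interacting analogue of the Unruh state
with these properties.

No upper bound on the temperature can be expected in general, because the
detector also registers radiation sent in from outside. In equilibrium,
however, the temperature is determined. A stationary state is called a
{\sl $\beta$-KMS state in $\E$} if for all real $f,g$ supported in $\E$
the function $G(t)=\langle\Psi(g),e^{\I tK}\Psi(f)\rangle$ has a bounded
holomorphic extension to $0\le\Im t\le\beta$ with
$G(t+\I\beta)=\overline{G(t)}$ for real $t$. The following theorem is a
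version of the result of Haag, Narnhofer and Stein \cite{HNS} which needs
neither a scaling limit nor a bifurcation surface.

\begin{theorem}\label{kms}
Suppose that $\E$ contains $N\cap\{\sigma<0\}$ and that the state is a
$\beta$-KMS state in $\E$. Then $\beta=2\pi/\kappa$, and
$\beta_f=2\pi/\kappa$ for all $f\in\G$.
\end{theorem}

\begin{proof}
The KMS condition with $g=f$ shows that $\Psi(f)$ lies in the domain of
$e^{-\beta K/2}$. So $\psi(t)=\Psi(f_{T+t})$ extends holomorphically to
$0\le\Im t\le\beta/2$, and Theorem \ref{main} gives
$\beta\le\beta_f\le2\pi/\kappa$ for $f\in\G$.

Suppose that $\beta<2\pi/\kappa$. The holomorphic functions $G(\zeta)$
and $\overline{G(\overline\zeta+\I\beta)}$ agree on the real axis and
hence on the whole strip. Therefore $G(t+\I\beta/2)$ is real. With
$\varphi$ and $\psi$ as in Prop.~\ref{setup}, this means that
$\langle\varphi(a),\psi(t+\I\beta/2)\rangle$ is real. We can thus apply
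Prop.~\ref{strips} with the roles exchanged, that is, with
$\phi_1=\psi$, $s_1=\beta/2$, $\phi_2=\varphi$ and $s_2=\pi/\kappa$. Its
second hypothesis is Prop.~\ref{setup},~2), and its conclusion
contradicts Prop.~\ref{setup},~3).
\end{proof}

\begin{rem}
Let $\Phi$ be any Wightman field which is not a multiple of the identity,
and take the accelerated laboratory of Prop.~\ref{examples},~1). By
\cite{BW} the vacuum is a KMS state in the wedge, so
$\beta_f=2\pi/\kappa$ for all $f\in\G$. The constant in Theorem
\ref{main} is therefore attained in every such theory, whether it is
interacting or not.
\end{rem}

\end{document}
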